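\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kl}{\mathrm{kl}}

\title{Polylogarithmic Overload from a Scrip System\\ for Two-Choice Hashing with Reinsertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Up to $m$ balls are stored in $n$ bins. Each ball has two fixed random
bins, may be deleted and reinserted arbitrarily often, and is never moved
while present. Bansal and Kuszmaul proved that, already on four bins, a
strategy that ignores the identities of the balls must let some bin exceed
the average by $m^{\Omega(1)}$. It has remained open whether any strategy
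can avoid this. We show that one can. With high probability, our strategy
keeps every load below $m/n+O(\log^7 m)$ throughout any polynomially long
oblivious sequence of operations, for all $n\le m$. The strategy runs an
internal scrip system whose fixed money supply has maximum entropy. It is
not computationally efficient.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many storage systems give each key two possible locations, chosen by
hashing. A lookup inspects both, and an insertion may use either, which
lets the system even out its load. Keys do not stay forever, however.
They are deleted, and often return with the same two locations as before.
Moving a stored key can be expensive, so it is natural to ask how well the
load can be balanced if a key must stay where it was put.

In the usual abstraction, keys are balls and locations are bins. There are
$n$ bins and at most $m$ balls at a time, and the \emph{overload} is the
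amount by which the largest load exceeds $m/n$. Without deletions, placing
each ball in the emptier of its bins gives overload $\log_2\log n+O(1)$,
however large $m$ is \cite{ABKU,BCSV}. Bansal and Kuszmaul \cite{BK} showed
that deletions defeat this greedy rule. They also gave a different rule
with overload $O(\log m)$, provided that every insertion comes with
\emph{fresh} random bins.

Reinsertions are much harder to handle, since a returning ball meets a
system that its own hash values have helped to shape. In this model the
greedy rule has overload $\log_2\log n+O(m/n)$ \cite{Cole,Vocking}. Always
using the first choice gives $O(\sqrt{(m/n)\log n})$ when $m\ge n\log n$.
With three choices, $O(\sqrt{(m/n)\log(m/n)}+\log\log n)$ is possible
\cite{Tiny}. All these bounds are polynomial in $m/n$. Bansal and Kuszmaul
\cite{BK} proved that polynomial overload is unavoidable for
\emph{ID-oblivious} strategies, which see the bins of an arriving ball but
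not its name: on four bins, polynomially many operations force overload
$m^{\Omega(1)}$.

Their proof leaves open what a general strategy can do. The known ways of
getting small overload all move balls. Dietzfelbinger and Weidling
\cite{DW} get constant overload with $O(m/n)$ expected moves per operation.
Bender, Kuszmaul, Shi, and Silver \cite{BKSS} recently reduced this to
$O(\log\log(m/n))$, and they regard the lower bound of \cite{BK} as strong
evidence that small overload is impossible without moves.

We show that no moves are needed. If the balls come from a universe of size
$U$, our strategy has overload $O(\log^7(mnU))$ at any given time, with
high probability, even if the sequence of operations is infinite. On four
bins, with $U$ polynomial in $m$, the best overload that can be guaranteed
with probability $1-1/\mathrm{poly}(m)$ is therefore $\log^{\Theta(1)}m$.

Our approach has parallels with the analysis of scrip systems by Friedman, Halpern,
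and Kash \cite{FHK}. They study an economy with a fixed money supply in
which holdings are capped by a threshold. Instead of following individual
agents, they observe that trade preserves a uniform distribution on the
states of the whole economy. They then use the fact that this distribution
is concentrated near maximum entropy \cite{Jaynes}. We also use a fixed
supply, a threshold, and entropy concentration, but we build the invariant
distribution into the money itself. Our notes are distinguishable, and the
total supply is a maximum-entropy measure. Whatever the adversary does, it
can only pass notes around. An account that holds an inverse-polynomial
share of the supply has nearly maximum entropy, and so has nearly typical
statistics. These statistics determine the bias with which a ball is
placed, so no history can make the biases large.

Several ingredients are borrowed. Letting balls hold tokens from a
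fixed stock is the idea behind the stone game of \cite{BK}, although stones
stand for bins and our notes stand for sets of balls.
Lemma~\ref{lem:entropy} follows the entropic proof of Chang's inequality
\cite{IMR}. Section~\ref{sec:divisible} uses the standard device of
decoupling by a random partition \cite{dlPG}.

Section~\ref{sec:model} gives the model, and Section~\ref{sec:scrip}
constructs the scrip system. Section~\ref{sec:divisible} uses it to balance
balls that can be split between their two bins.
Section~\ref{sec:indivisible} removes the splitting and proves the main
theorem. Section~\ref{sec:limits} discusses what the strategy requires, and
Section~\ref{sec:conclusion} lists some open questions.

\section{The Model}\label{sec:model}

There are $n\ge2$ bins, and the balls have names in $[U]=\{1,\dots,U\}$,
where $U\ge2$. Each name $x$ has a \emph{hash} $h(x)=(h_1(x),h_2(x))$,
uniform on $\Sigma=[n]^2$ and independent of the other hashes.\footnote{In
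\cite{BK} the two bins are distinct. As noted there, a strategy can
simulate our model by resetting $h_2(x)$ to $h_1(x)$ with probability
$1/n$. We do this once for each name.}
An adversary fixes a finite or infinite sequence of insertions and
deletions, without seeing $h$ or the coins of the strategy. It may insert
any absent ball and delete any present one, as long as at most $m$ balls
are present.

The strategy knows $n$, $m$, and $U$, and learns $h(x)$ when $x$ is first
inserted. At each insertion of $x$ it puts $x$ in bin $h_1(x)$ or $h_2(x)$,
where $x$ stays until it is deleted. Since names can be renumbered in order
of first appearance, $U$ need only bound the number of distinct balls used.

We keep the balls in $m$ \emph{slots}. A deleted ball leaves a tombstone in
its slot, which we continue to count toward the load of its bin. This can
only overstate the loads. A returning ball replaces its own tombstone if
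that still exists. Otherwise, an inserted ball takes the first slot that is
unused or holds a tombstone, erasing the tombstone. We call each insertion
a \emph{step}, and use the following notation.
\begin{itemize}
\item $x_s$ is the name inserted at step $s$.
\item $P_t$ is the set of steps that occupy the slots after step $t$. Thus
$|P_t|\le m$, and the names $x_s$ with $s\in P_t$ are distinct. Both $x_s$
and $P_t$ are determined by the adversary's sequence alone.
\item $e_x$ is a unit vector of $\R^U$, and $\chi_i$ is a unit vector of
$\R^n$.
\item For $\tau=(\tau_1,\tau_2)\in\Sigma$, we let
$f(\tau)=(\chi_{\tau_1}+\chi_{\tau_2})/2-\one/n$ and
$\delta(\tau)=\chi_{\tau_1}-\chi_{\tau_2}$. We abbreviate $f(h(x_s))$ and
$\delta(h(x_s))$ as $f_s$ and $\delta_s$.
\item $z_s$ is $1/2$ if the ball of step $s$ goes to its first bin, and
$-1/2$ if it goes to its second.
\end{itemize}
The load vector after step $t$, tombstones included, is
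\begin{equation}\label{eq:load}
\frac{|P_t|}{n}\,\one+\sum_{s\in P_t}(f_s+z_s\delta_s).
\end{equation}
Our task is to keep the sum small. All constants hidden by $O(\cdot)$ are
absolute.

Some dependence on $m$ is necessary if the guarantee is to hold with
probability $1-1/\mathrm{poly}(m)$, as the following standard observation
shows (cf.\ \cite{BK}).

\begin{proposition}\label{pro:lower}
Let $n=4$ and $k\le m$. After $m$ distinct balls are inserted, every
strategy has overload at least $k/4$ with probability at least $4^{-k}$.
\end{proposition}

\begin{proof}
After $m-k$ insertions, the two fullest bins hold at least $(m-k)/2$ balls.
With probability $4^{-k}$, all choices of the remaining $k$ balls lie in
these two bins. One of them then ends with at least $(m+k)/4$ balls.
\end{proof}

\section{The Scrip System}\label{sec:scrip}

We first solve a deterministic problem in which the hashes play no part.
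Step $s$ brings a coefficient $c_s\in[-1,1]$ and contributes the vector
$c_se_{x_s}$. We may add a small correction $u_s\in\R^U$, which stays until
the slot is reused. Our goal is to keep
\[
D_t=\sum_{s\in P_t}(c_se_{x_s}+u_s)
\]
small at all times. Later, $e_x$ will be replaced by the random imbalance
that $h(x)$ causes in a bin.

Fix $q\in(0,1/4]$, and let
\[
L=20\ln(mU/q),\qquad r=\lceil\log_2U\rceil,\qquad
N=\lceil260rL/q\rceil,\qquad W=4m+72N.
\]
These choices give $r\le L$, $W\le e^L$, and $e^{-L}\le q/4$.

A \emph{note} is a point $\omega\in\{0,1\}^U$. It \emph{bears} the name $x$
if $\omega_x=1$. Let $\mu$ be the maximum-entropy distribution under which
each name is borne with probability $q$, so that the coordinates are
independent. The \emph{money supply} is the measure $W\mu$, and a
\emph{holding} is a measure $\alpha$ with $0\le\alpha\le W\mu$. We write
$|\alpha|$ for its mass and $\alpha[x]$ for the mass of its notes that bear
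$x$. Its \emph{excess} is the vector
\[
d(\alpha)=\bigl(\alpha[x]-q|\alpha|\bigr)_{x\in[U]}.
\]
Excess is additive, and the whole supply has excess $0$.

We impose a threshold on holdings. Call $\alpha$ \emph{clean} if
$\alpha[x]\le4q|\alpha|$ for all $x$. A \emph{blank ticket} is a clean
holding of mass $4$. A \emph{ticket for $x$} is a holding of mass $4$ with
$1\le\alpha[x]\le1+16q$ and $\alpha[y]\le16q$ for all $y\ne x$.

Let $\kl(p,q)$ denote the relative entropy of a coin of bias $p$ with
respect to one of bias $q$. We use the standard inequality
\begin{equation}\label{eq:kl}
\kl(p,q)\ge\frac{(p-q)^2}{2\max(p,q)}.
\end{equation}
In particular, $\kl(p,q)\ge p/8$ when $p\ge2q$. Given a probability measure
$\beta$ on notes, a set $S$ of names, and $x\notin S$, let
\[
p_{x,S}(\omega)=\beta(\omega_x=1\mid\omega_S),\qquad
\kappa(x,S)=\E_\beta\,\kl(p_{x,S},q).
\]

\begin{lemma}\label{lem:entropy}
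Let $\alpha$ be a holding with $|\alpha|\ge1$, and let
$\beta=\alpha/|\alpha|$.
\begin{enumerate}
\item[(a)] For every $S$, we have $\sum_{x\notin S}\kappa(x,S)\le L$.
\item[(b)] If $\alpha$ is clean, then $\|d(\alpha)\|_\infty\le3q|\alpha|$
and $\|d(\alpha)\|_2\le6\sqrt{qL}\,|\alpha|$. If $\alpha$ is a ticket for
$x$, the same bounds hold for $d(\alpha)-e_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\beta\le W\mu$, the relative entropy of $\beta$ with respect to
$\mu$ is at most $\ln W\le L$. By the chain rule, $L$ also bounds the
expected relative entropy of the coordinates outside $S$, given $\omega_S$.
Relative entropy with respect to a product measure is at least the sum of
the relative entropies of the marginals. This proves (a).

Taking $S=\emptyset$ and using \eqref{eq:kl}, the sum of $(\beta[y]-q)^2$
over the names $y$ with $\beta[y]\le4q$ is at most $8qL$. This gives the
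Euclidean bound for clean holdings. For a ticket, the remaining coordinate
is $\alpha[x]-1-4q\in[-4q,12q]$, and
$4\sqrt{8qL}+12q\le24\sqrt{qL}$. The bounds on $\|\cdot\|_\infty$ follow
from the definitions.
\end{proof}

Thus a ticket for $x$ has excess $e_x$ plus a small correction, however it
was obtained. It remains to produce tickets on demand without ever crossing
the threshold.

A \emph{pool} is a clean holding of mass $32N$. Fix a pool and let $\beta$
be its normalization. Call the names in $H=\{y:\beta[y]>2q\}$ \emph{heavy}.
Write each name with $r$ binary digits. For $x\notin H$ and $b\in[r]$, let
\[
S_b(x)=H\cup\{y:\text{the $b$th digits of $y$ and $x$ differ}\}.
\]
None of these sets contains $x$, and every other name lies in at least one
of them. We say that $x$ is \emph{available} in the pool if $x\notin H$ and
$\sum_b\kappa(x,S_b(x))\le q/128$.

\begin{lemma}\label{lem:issue}
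At most $N$ names are unavailable in a pool. Moreover, any $2N$ requests
can be served online from the pool, if each asks for a blank ticket or for
a ticket for an available name, and no name is requested twice. At every
stage the remainder $\alpha$ is clean, and
$\alpha[y]\le4q|\alpha|-1$ for all $y\notin H$.
\end{lemma}

\begin{proof}
A heavy name $y$ has $\kl(\beta[y],q)\ge q/4$, so $|H|\le4L/q$ by
Lemma~\ref{lem:entropy}(a). There are at most $2r$ different sets $S_b(x)$,
so the same lemma gives
$\sum_{x\notin H}\sum_b\kappa(x,S_b(x))\le2rL$. Hence at most
$4L/q+256rL/q\le N$ names are unavailable.

For a blank ticket we issue $4\beta$. Now suppose that $x$ is requested.
Let $X$ be the set of names requested so far, including $x$. Let $E_x$ be
the set of notes $\omega$ such that
\[
\omega_x=1,\qquad p_{x,S_b(x)}(\omega)\le2q\ \text{ for all $b$},\qquad
\sum_{y\in X}\omega_y\le12qN.
\]
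We claim that $\beta(E_x)\ge q/2$. By convexity,
$\kl(\beta[x],q)\le q/128$, so $\beta[x]\ge7q/8$ by \eqref{eq:kl}. Among
the notes bearing $x$, the second condition removes mass at most
\[
\sum_b\E_\beta\bigl[p_{x,S_b(x)}\one\{p_{x,S_b(x)}>2q\}\bigr]
\le8\sum_b\kappa(x,S_b(x))\le q/16.
\]
Under $\mu$, the sum in the third condition has mean at most $2qN$, so by
the Chernoff bound it exceeds $12qN$ with probability at most $2^{-12qN}$.
The third condition therefore removes $\beta$-mass at most
$e^L2^{-12qN}\le e^{-L}\le q/4$. The claim follows.

Let $\nu_x=\beta(\,\cdot\mid E_x)$. By the claim and the second condition,
the law of $\omega_{S_b(x)}$ under $\nu_x$ is at most four times its law
under $\beta$, for every $b$. This has two consequences. First,
$\nu_x[y]\le4\beta[y]$ for every $y\ne x$. Second, the law of $\omega_H$
under $\nu_x$ has a density $g\le4$ with respect to its law under $\beta$.
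We issue
\[
\nu_x+(4-g(\omega_H))\,\beta.
\]
This measure has mass $4$, and its marginal on $\omega_H$ is exactly that
of $4\beta$. So a heavy name $y$ gets mass $4\beta[y]\le16q$. Any other
$y\ne x$ gets at most $8\beta[y]\le16q$, and $x$ gets between $1$ and
$1+8q$. It is therefore a ticket for $x$.

We next check that the pool is not overdrawn. A note lies in at most $12qN$
of the sets $E_x$, by the third condition applied to the last such $x$.
Thus $\sum_x\nu_x\le12qN\cdot(2/q)\beta=24N\beta$. The other parts of the
tickets sum to at most $8N\beta$. The total is at most $32N\beta$, which is
the pool.

Finally, every ticket takes exactly its proportional share of each heavy
name, so $\alpha[y]=|\alpha|\beta[y]\le4q|\alpha|$ for $y\in H$. Since
$|\alpha|\ge24N$, for $y\notin H$ we have
$\alpha[y]\le64qN\le4q|\alpha|-1$.
\end{proof}

The adversary may, of course, insert an unavailable name. We prepare for
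this by choosing each pool well before it is used, and setting aside
tickets for the few names that it will be unable to supply.

\begin{theorem}\label{thm:scrip}
There is a deterministic rule that chooses $u_s$ from the first $s$ steps
and their coefficients so that, for all $s$ and $t$,
\[
\|u_s\|_\infty=O(q),\quad \|u_s\|_2=O(\sqrt{qL}),\quad
\|D_t\|_\infty=O(L^2),\quad \|D_t\|_2=O(L^{5/2}/\sqrt q).
\]
Moreover, $u_s$ and $D_s$ vanish outside $\{x_1,\dots,x_s\}$.
\end{theorem}

\begin{proof}
It suffices to treat $c_s\in\{0,1\}$. In general, write
$c_s=\sum_{k\ge1}2^{-k}(c^+_{s,k}-c^-_{s,k})$ with digits in $\{0,1\}$, run
one copy of the rule for each $k$ and each sign, and combine the outputs
with the same weights. This at most doubles the bounds.

We divide the supply among the $m$ slots, which hold one ticket each, a
\emph{current pool}, a \emph{next pool}, a clean \emph{reserve}, and a
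\emph{drawer} of spare named tickets. Initially the drawer is empty, each
slot holds $4\mu$, each pool is $32N\mu$, and the reserve is $8N\mu$. Steps
are grouped into \emph{epochs} of length $N$. At the start of each epoch,
the following will hold:
\begin{enumerate}
\item[(i)] there is at most one ticket for each name;
\item[(ii)] there is a ticket, in a slot or in the drawer, for each name
that is unavailable in the current pool;
\item[(iii)] the drawer holds at most $2N$ tickets.
\end{enumerate}
They hold initially, when all names are available. Availability and
heaviness always refer to a pool as it was before anything was drawn from
it.

At step $s$, the slot being used gives up its ticket. A named ticket goes
to the drawer, and a blank one is added to the reserve. If $c_s=0$, the
slot gets a blank ticket from the current pool. If $c_s=1$, it gets a
ticket for $x_s$. No other slot can hold one, since the names in the slots
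are distinct. If there is one in the drawer, we use it. Otherwise $x_s$ is
available by (ii), and we issue one from the current pool. In all cases, if
$\alpha$ is the slot's new ticket, we set
\[
u_s=d(\alpha)-c_se_{x_s}.
\]
The bounds on $u_s$ follow from Lemma~\ref{lem:entropy}(b).

At the end of the epoch, consider each name that is unavailable in the next
pool and has no ticket. By (ii) it is available in the current pool, so we
issue a ticket for it and put that in the drawer. In the whole epoch we
have made at most $2N$ requests and repeated no name, so
Lemma~\ref{lem:issue} applies.

We then take out of the drawer every ticket whose name is available in both
pools. We merge these tickets, the reserve, and the remainder of the
current pool into one holding $Q$. Each of these tickets exceeds the
threshold only in its own name, and by at most $1$. Their names are
distinct and are not heavy in the current pool, so the slack in
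Lemma~\ref{lem:issue} absorbs this, and $Q$ is clean. At most $2N$ tickets
remain in the drawer, so
\[
|Q|\ge W-4m-32N-8N=32N.
\]
The next pool now becomes current. The holding $(32N/|Q|)\,Q$ becomes the
next pool, and the rest of $Q$ becomes the reserve. Properties (i)--(iii)
hold again.

The vector $D_t$ is the total excess of the slots. Because the supply is
fixed and has excess $0$, it is also minus the total excess of the money
outside the slots. That money has mass $72N$. It consists of at most $3N$
tickets for distinct names, together with a clean holding of mass at least
$32N$. By Lemma~\ref{lem:entropy}(b),
\[
\|D_t\|_\infty\le1+216qN,\qquad \|D_t\|_2\le\sqrt{3N}+432N\sqrt{qL}.
\]
Since $N=O(L^2/q)$, these are the required bounds.

For the last claim, suppose that $x$ has not yet appeared. By induction, in
every holding constructed so far, $\omega_x$ has bias $q$ and is
independent of the other coordinates. Indeed, this makes $x$ available in
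both pools, so no ticket is issued for it. It also makes the sets $E_y$ and
the densities $g$ independent of $\omega_x$, so issuing and merging
preserve the property. Hence every excess vanishes at $x$.
\end{proof}

\section{The Game With Divisible Balls}\label{sec:divisible}

We now bring in the hashes, but allow real numbers in place of the $z_s$ in
\eqref{eq:load}. To prepare for rounding, we also let step $s$ carry a sign
$\varepsilon_s\in\{-1,1\}$, fixed independently of $h$. We look for small
biases $y_s$ that control
\[
R_t=\sum_{s\in P_t}\bigl(f_s+(\varepsilon_s+y_s)\delta_s\bigr).
\]

Theorem~\ref{thm:scrip} tells us what correction each ball should make.
But a ball can shift weight only between its own two bins, so it makes this
correction only on average over its hash. The error is a new imbalance,
smaller than the original one, which we correct in the same way. The
difficulty is that the coefficients of the new imbalance depend on $h$. We
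handle this by revealing the hashes one random group at a time, and
averaging over the grouping.

\begin{theorem}\label{thm:divisible}
There is a constant $C$ such that, for every $\lambda\ge C\ln(mnU)$, there
is a rule with the following properties. It computes $y_s$ from the first
$s$ steps, their signs, and their hashes. It always has
$|y_s|\le1/(16\sqrt\lambda)$. For every sequence of steps and signs and
every $t$,
\[
\E_h\bigl(\|R_t\|_\infty-C\lambda^{13/2}\bigr)^+\le e^{-3\lambda/4}.
\]
\end{theorem}

\begin{proof}
Let $J=\lceil\log_2(4m)\rceil\le\lambda$, $\eta=1/(64\sqrt\lambda)$, and
$\gamma_j=2\eta^j$. We use Theorem~\ref{thm:scrip} with
$q=1/(C_1n\lambda^5)$, where $C_1$ is a large constant chosen below. Note
that $L=O(\lambda\ln C_1)$. Let $\Pi$ be the orthogonal projection of
$\R^n$ onto the vectors with sum zero. For a bin $i$, let
$b_i(\tau)=\one\{i\in\{\tau_1,\tau_2\}\}+1/n$. For uniform $\tau$,
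\begin{equation}\label{eq:moments}
\E_\tau b_i(\tau)^2=O(1/n),\qquad
\E_\tau\bigl[\delta(\tau)\delta(\tau)^{\mathsf T}\bigr]=(2/n)\,\Pi.
\end{equation}

Give each name $x$ an independent uniform label $\ell(x)\in[J]$. The labels
are only variables of integration; the rule does not sample them. The
\emph{view} $\pi_j$ records $(\ell(x),h(x))$ for the names with
$\ell(x)\le j$, and marks the other names as hidden. Let $\pi_j^x$ be the
same view with $x$ marked as hidden.

For $j=0,\dots,J$ we construct functions $F^j_s(\pi,\tau)$, where $\pi$ is
a value of $\pi_j^{x_s}$ and $\tau\in\Sigma$. Their values are vectors in
$\R^n$ with sum zero, and they satisfy
\begin{equation}\label{eq:invariant}
\E_\tau F^j_s(\pi,\tau)=0,\qquad |F^j_s(\pi,\tau)_i|\le\gamma_jb_i(\tau).
\end{equation}
The \emph{level-$j$ imbalance} of step $s$ is
\[
G^j_s=\E\bigl[F^j_s(\pi_j^{x_s},h(x_s))\bigm|h\bigr].
\]
We start with $F^0_s(\pi,\tau)=f(\tau)+\varepsilon_s\delta(\tau)$, which
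satisfies \eqref{eq:invariant}. Now fix $j<J$, and suppose that $F^j$ has
been constructed.

\emph{Computing the corrections.}
For each value $\pi$ of $\pi_j$, each bin $i$, and each $\tau\in\Sigma$,
run a copy of the rule of Theorem~\ref{thm:scrip}. In this copy,
$c_s=F^j_s(\pi,\tau)_i/(\gamma_jb_i(\tau))$ if $x_s$ is hidden in $\pi$,
and $c_s=0$ otherwise. Call its outputs $u_s^{\pi,i,\tau}$ and
$D_t^{\pi,i,\tau}$.

For a real array $a(x,\tau)$ that is determined by $\pi_j$, let
\[
\Lambda(a)=J\sum_{x:\,\ell(x)>j}\bigl(X_x-\E[X_x\mid\pi_j]\bigr),
\qquad X_x=\one\{\ell(x)=j+1\}\,a(x,h(x)).
\]
This is linear in $a$ and is a function of $\pi_{j+1}$. Define vectors
$A_s,B_t\in\R^n$ by letting $A_{s,i}$ and $B_{t,i}$ be the values of
$\Lambda$ on the arrays
\[
\gamma_jb_i(\tau)\,u_s^{\pi_j,i,\tau}(x)\qquad\text{and}\qquad
\gamma_jb_i(\tau)\,D_t^{\pi_j,i,\tau}(x).
\]
Apply $\Lambda$ to the definition of $D_t$. Since $F^j_s$ has mean zero in
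$\tau$, we get
\[
\sum_{s\in P_t}\Bigl(J\,\one\{\ell(x_s)=j+1\}\,
F^j_s(\pi_j^{x_s},h(x_s))+A_s\Bigr)=B_t.
\]
The label $\ell(x_s)$ is independent of $h$ and $\pi_j^{x_s}$, and equals
$j+1$ with probability $1/J$. Averaging over the labels therefore gives
\begin{equation}\label{eq:identity}
\sum_{s\in P_t}\bigl(G^j_s+\E[A_s\mid h]\bigr)=\E[B_t\mid h].
\end{equation}

Given $\pi_j$, the arrays are fixed, the terms of $\Lambda$ are
independent, and the hidden hashes are uniform. Suppose that
$a(x,\tau)=\gamma_jb_i(\tau)v^\tau(x)$, where $\|v^\tau\|_2\le M_2$ and
$\|v^\tau\|_\infty\le M_\infty$ for all $\tau$. By \eqref{eq:moments}, the
$X_x$ have total variance $O(\gamma_j^2M_2^2/n)$, and each is at most
$2\gamma_jM_\infty$ in absolute value. Bernstein's inequality shows that,
with probability at least $1-2e^{-\lambda}$,
\[
|\Lambda(a)|=O\bigl(J\gamma_j(M_2\sqrt{\lambda/n}+M_\infty\lambda)\bigr).
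\]
For $A_{s,i}$ we can take $M_2=O(\sqrt{qL})$ and $M_\infty=O(q)$. The bound
is then $O\bigl(\gamma_j\sqrt{(\ln C_1)/C_1}\,/(n\sqrt\lambda)\bigr)$, and
we fix $C_1$ so large that this is at most $\gamma_{j+1}/(2n)$. For
$B_{t,i}$ we can take $M_2=O(\sqrt n\,\lambda^5)$ and
$M_\infty=O(\lambda^2)$. Thus each of the bounds
\begin{equation}\label{eq:good}
|A_{s,i}|\le\gamma_{j+1}/(2n),\qquad |B_{t,i}|=O(\gamma_j\lambda^{13/2})
\end{equation}
fails with probability at most $2e^{-\lambda}$. Even when they fail,
$|A_{s,i}|$ and $|B_{t,i}|$ are $O(U\lambda^3)$.

Let $\tilde A_s$ be $A_s$ with each coordinate clipped to
$[-\gamma_{j+1}/(2n),\gamma_{j+1}/(2n)]$, and let $V_s=\Pi\tilde A_s$. Then
$V_s$ is a function of $\pi_{j+1}$, and $\|V_s\|_\infty\le\gamma_{j+1}/n$.

\emph{Making the corrections.}
For a value $\pi$ of $\pi_{j+1}^{x_s}$, let
\[
V_s(\pi,\tau)=\E\bigl[V_s\bigm|\pi_{j+1}^{x_s}=\pi,\ h(x_s)=\tau\bigr],
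\qquad \hat V_s(\pi)=\E_\tau V_s(\pi,\tau).
\]
The first expectation is just an average over the label of $x_s$. Define
\begin{align*}
y^j_s&=\frac n2\,\E\bigl[\langle\delta_s,\hat V_s(\pi_{j+1}^{x_s})\rangle
\bigm|h\bigr],\\
F^{j+1}_s(\pi,\tau)&=\frac n2\,\langle\delta(\tau),\hat V_s(\pi)\rangle\,
\delta(\tau)-V_s(\pi,\tau).
\end{align*}
Then $|y^j_s|\le\gamma_{j+1}$. The function $F^{j+1}_s$ has mean zero in
$\tau$, by \eqref{eq:moments} and the fact that $\Pi\hat V_s=\hat V_s$. The
bound on $V_s$ gives $|F^{j+1}_s(\pi,\tau)_i|\le\gamma_{j+1}b_i(\tau)$. So
\eqref{eq:invariant} holds at level $j+1$. By construction,
\begin{equation}\label{eq:execute}
y^j_s\delta_s=\E[V_s\mid h]+G^{j+1}_s.
\end{equation}

\emph{Summing the levels.}
Let $y_s=\sum_{j<J}y^j_s$, so that $|y_s|\le4\eta=1/(16\sqrt\lambda)$. By
induction on $j$ and the last claim of Theorem~\ref{thm:scrip}, $y_s$
depends only on the first $s$ steps, their signs, and their hashes.

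We now display the level as a superscript. By \eqref{eq:execute},
\[
R_t=\sum_{j<J}\ \sum_{s\in P_t}\bigl(G^j_s+\E[V^j_s\mid h]\bigr)
+\sum_{s\in P_t}G^J_s.
\]
The last sum has $\ell_\infty$ norm at most $2m\gamma_J\le1$. Applying
$\Pi$ to \eqref{eq:identity}, we see that the term for level $j$ equals
\[
\Pi\,\E\Bigl[B^j_t+\sum_{s\in P_t}(\tilde A^j_s-A^j_s)\Bigm|h\Bigr].
\]
Let $\mathcal B_j$ be the event that \eqref{eq:good} fails at level $j$ for
some bin and some $s\in P_t$. It has probability $O(mne^{-\lambda})$.
Outside $\mathcal B_j$, the vector inside the expectation is just $B^j_t$,
and its norm is $O(\gamma_j\lambda^{13/2})$. On $\mathcal B_j$, its norm is
$O(mU\lambda^3)$. As $\Pi$ at most doubles the $\ell_\infty$ norm,
\[
\|R_t\|_\infty\le O(\lambda^{13/2})
+O(mU\lambda^3)\sum_{j<J}\Pr(\mathcal B_j\mid h).
\]
The second term has expectation $O(m^2nU\lambda^4e^{-\lambda})$, which is
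at most $e^{-3\lambda/4}$ if $C$ is large enough.
\end{proof}

\section{The Game With Indivisible Balls}\label{sec:indivisible}

A real ball must go entirely into one bin. We would like to treat the
rounding errors as the signs $\varepsilon_s$, but they depend on $h$, so
Theorem~\ref{thm:divisible} does not apply to them. We therefore keep only
the part of the rule that is linear in the signs. A linear rule works for
any bounded martingale differences.

\begin{theorem}\label{thm:main}
There is a constant $C'$ such that, for all $n$, $m$, $U$, and
$\lambda\ge C'\ln(mnU)$, some two-choice strategy that never moves a ball
has the following property. For every oblivious sequence of insertions,
deletions, and reinsertions, and at every fixed time, the maximum load is
at most
\[
m/n+C'\lambda^7
\]
with probability at least $1-e^{-\lambda/2}$.
\end{theorem}

\begin{proof}
Take the rule of Theorem~\ref{thm:divisible}, and let $\E_\varepsilon$
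denote an average over independent uniform signs. Define
\[
y_{s,0}=\E_\varepsilon y_s,\qquad
y_{s,k}=\E_\varepsilon[\varepsilon_ky_s]\quad(1\le k\le s).
\]
The strategy can compute these numbers at step $s$. By Bessel's inequality,
$\sum_{k=0}^sy_{s,k}^2\le1/(256\lambda)$.

The strategy records a number $\zeta_s$ at each step. At step $s$ it
computes
\[
\bar z_s=y_{s,0}+\sum_{1\le k<s}y_{s,k}\zeta_k.
\]
If $|\bar z_s|\le1/2$, it draws $z_s\in\{-1/2,1/2\}$ with mean $\bar z_s$,
places the ball accordingly, and sets
$\zeta_s=(z_s-\bar z_s)/(1+y_{s,s})$. Otherwise the step \emph{fails}: the
ball goes to its first bin, and $\zeta_s=0$. At a step that does not fail,
\begin{equation}\label{eq:linear}
z_s=\zeta_s+y_{s,0}+\sum_{k=1}^sy_{s,k}\zeta_k.
\end{equation}

Given $h$, the $y_{s,k}$ are constants, and the $\zeta_k$ are martingale
differences with $|\zeta_k|\le2$. For constants $a_k$, Azuma's inequality
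gives
\begin{equation}\label{eq:azuma}
\Pr\Bigl(\Bigl|\sum_ka_k\zeta_k\Bigr|>\theta\Bigm|h\Bigr)
\le2\exp\Bigl(-\theta^2\Big/\Bigl(8\sum_ka_k^2\Bigr)\Bigr).
\end{equation}
Taking $\theta=1/4$, we see that each step fails with probability at most
$2e^{-2\lambda}$.

Fix $t$, and suppose that no step in $P_t$ fails. By \eqref{eq:linear},
\[
\sum_{s\in P_t}(f_s+z_s\delta_s)
=\E_\varepsilon R_t+\sum_{k=1}^t\zeta_k\,\E_\varepsilon[\varepsilon_kR_t].
\]
Failures at steps outside $P_t$ do not affect this identity.

Let $\Delta=C\lambda^{13/2}$. Since $\|R_t\|_\infty\le3m$, we have
$\|R_t\|_\infty^2\le\Delta^2+6m(\|R_t\|_\infty-\Delta)^+$. By
Theorem~\ref{thm:divisible} and Markov's inequality, with probability at
least $1-6me^{-3\lambda/4}$ over $h$,
\[
\E_\varepsilon\|R_t\|_\infty^2\le\Delta^2+1.
\]
For such an $h$ and any bin $i$, Bessel's inequality gives
\[
(\E_\varepsilon R_{t,i})^2
+\sum_k\bigl(\E_\varepsilon[\varepsilon_kR_{t,i}]\bigr)^2\le\Delta^2+1.
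\]
Apply \eqref{eq:azuma} with $\theta=\sqrt{8\lambda(\Delta^2+1)}$. Except
with probability $2e^{-\lambda}$, the $i$th coordinate of the right-hand
side of the identity is $O(\Delta\sqrt\lambda)=O(\lambda^7)$. By
\eqref{eq:load}, all loads are thus at most $m/n+O(\lambda^7)$, except with
probability
\[
6me^{-3\lambda/4}+2me^{-2\lambda}+2ne^{-\lambda}\le e^{-\lambda/2}.
\]
Deletions between steps only reduce the true loads.
\end{proof}

A sequence of $T$ operations uses at most $T$ names. Taking $U=T$ and a
union bound over time gives the following.

\begin{corollary}\label{cor:poly}
For every constant $k\ge1$ and all $2\le n\le m$, there is a two-choice
strategy that never moves a ball and has the following guarantee. On any
oblivious sequence of $m^k$ insertions, deletions, and reinsertions, with
probability at least $1-m^{-k}$, no load ever exceeds
$m/n+O(k^7\log^7m)$.
\end{corollary}

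By Proposition~\ref{pro:lower}, for $n=4$ only the exponent $7$ can be
improved. For ID-oblivious strategies, the answer in the same setting is
$m^{\Theta(1)}$ \cite{BK}.

\section{Identities and Computation}\label{sec:limits}

Our result is consistent with the lower bound of \cite{BK} because tickets
are tied to names. When the adversary recycles a set of balls, it changes
the statistics of those names in the pool, and the tickets issued for them
later change accordingly. If it concentrates on a few names, they become
unavailable, and their tickets move between the slots and the drawer
without being merged into any pool. A strategy that cannot recognize a
returning ball can do neither of these things.

The cost is computational. A holding is a measure on $2^U$ notes, and the
biases are averages over exponentially many labelings and signs.
Theorem~\ref{thm:main} shows that there is no information-theoretic
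obstacle to small overload, but it does not give a practical hash table.
The strategy must also know $m$ and $U$. Finally, when $m/n$ is below a
suitable power of $\log m$, the earlier bounds \cite{Cole,Vocking,Tiny} are
smaller than ours. Our improvement is in the heavily loaded range, where
those bounds grow polynomially.

\section{Conclusion}\label{sec:conclusion}

Two choices suffice for polylogarithmic overload under deletions and
reinsertions, without moving any ball. The reason is that a conserved money
supply of maximum entropy limits how much bias any history can accumulate.
Several questions remain.
\begin{itemize}
\item Can the same bound be achieved in polynomial time? The only
inefficient steps are those described in Section~\ref{sec:limits}, but
each of them would need a replacement.
\item What is the right power of the logarithm? We have not tried to
optimize it.
\item Can the dependence on $U$ be removed, so that the guarantee holds for
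infinite sequences over an unbounded set of names?
\item Can $m$ be replaced by the largest number of balls seen so far, as it
can when every insertion has fresh choices \cite{BK}?
\end{itemize}

\end{document}
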